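\documentclass{amsproc}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{problem}{Problem}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{notation}{Notation}
\newtheorem{remark}{Remark}

\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\D{{\mathbb D}}
\def\F{{\mathbb F}}
\def\LL{{\mathbb L}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cG{{\mathcal G}}
\def\cO{{\mathcal O}}
\def\cT{{\mathcal T}}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rat}{rat}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[The spectral Moore problem for algebraic graphs]{Holonomic kernels, Cartan matrices and the spectral Moore problem for algebraic graphs}
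\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An incidence variety $I\subset P\times L$ over a finite field defines a sequence of bipartite graphs with about $q^n$ vertices on each side and degree $d\sim q^s$. In characteristic large with respect to the complexity of the equations, we determine the largest value of $n/s$ for which the second eigenvalue can be at most $(\theta+o(1))\sqrt d$. It is $1$, $2$, $3$ or $5$ according as $\theta^2$ lies in $[0,1)$, $[1,2)$, $[2,3)$ or $[3,4)$, whereas the exponent in the spectral Moore bound tends to infinity as $\theta\to2$. Thus these graphs obey the Alon--Boppana bound as soon as $n>5s$, and the constant $5$ is optimal. The proof attaches a Cartan matrix to $I$, using ranks over skew fields of differential operators, and shows that it is of finite type.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

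By the theorem of Alon and Boppana \cite{Ni}, only finitely many connected $d$-regular graphs have second eigenvalue at most a given number $\lambda<2\sqrt{d-1}$. The {\it spectral Moore problem} asks for the order of the largest one. Let $b(d,\lambda)$ denote this maximal order among bipartite graphs. When the degree grows, the natural scale for $\lambda$ is $\sqrt d$, and the problem takes the following form.

\begin{problem}\label{prob:moore}
Given $\theta<2$, find the rate of growth of $b(d,\theta\sqrt d)$ as $d\to\infty$.
\end{problem}

The general upper bounds come from linear programming. They are due to Cioab\u a, Koolen, Nozaki and Vermette \cite{CKNV} and, in the bipartite case, to Cioab\u a, Koolen and Nozaki \cite{CKN}; see also \cite{La} for semiregular graphs and \cite{Gu} for bounded $\lambda$. They give
\begin{equation}\label{eq:LP}
b(d,\theta\sqrt d)=O(d^{\,k})\qquad\text{whenever}\qquad\theta<2\cos\frac{\pi}{k+2}.
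\end{equation}
Projective planes, generalized quadrangles and generalized hexagons realize the exponents $2$, $3$ and $5$, at $\theta=1$, $\sqrt2$ and $\sqrt3$. The estimate \eqref{eq:LP} also leaves room for the exponent $4$ at the golden ratio, and for arbitrarily large exponents as $\theta\to2$. The nonexistence theorems of Feit and Higman \cite{FH} and of \cite{CKN} concern distance-regular graphs which meet a bound exactly, so they do not restrict the exponent.

The three extremal families just mentioned consist of the rational points of a fixed incidence variety. In this paper we solve Problem \ref{prob:moore} for constructions of that kind, in large characteristic. An {\it algebraic graph} $\cG$ is an irreducible subvariety $I\subset P\times L$, where $\dim P=\dim L=n$, whose two projections have irreducible generic fibers of dimension $s$ (see Definition \ref{def:graph}). If it is defined over a finite field $k$, then every finite extension $\F_q$ of $k$ gives a bipartite graph $\cG(\F_q)$ of average degree $d\sim q^s$, with about $d^{\,n/s}$ vertices on each side. We set
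$$
\theta(\cG):=\limsup_{q\to\infty}\frac{\lambda_2(\cG(\F_q))}{q^{s/2}},
$$
where $\F_q$ runs over all finite extensions of $k$. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $c$ and every $\theta\in[0,2)$ there is a number $p_0$ with the following property. If $\cG$ is an algebraic graph of complexity at most $c$ over a finite field of characteristic at least $p_0$, and $\theta(\cG)\le\theta$, then $n/s\le e(\theta)$, where:
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c||c|c|c|c|}
\hline
$\theta$&$[0,1)$&$[1,\sqrt2)$&$[\sqrt2,\sqrt3)$&$[\sqrt3,2)$\\\hline
$e(\theta)$&$1$&$2$&$3$&$5$\\\hline
\end{tabular}
\end{center}
\end{theorem}

Every entry of the table is attained, and at $\theta=2$ the ratio $n/s$ is unbounded; both facts follow from known constructions (Section \ref{sec:examples}). The last column gives the exact range of validity of the Alon--Boppana bound for algebraic graphs.

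\begin{corollary}\label{cor:AB}
Fix $c$ and $\varepsilon>0$. In sufficiently large characteristic, every algebraic graph of complexity at most $c$ with $n>5s$ satisfies $\theta(\cG)>2-\varepsilon$.
\end{corollary}

To prove Theorem \ref{thm:main} we pass from a sequence of algebraic graphs in growing characteristic to a limit $\cG$ over $\C$ (Definition \ref{def:limit}). The intersection cohomology $D$-module of $I$ is a bimodule over the rings of differential operators of $P$ and $L$. Its left and right ranks $a$ and $b$ are finite, and they define a Cartan matrix $C(\cG)=\left(\begin{smallmatrix}2&-a\\-b&2\end{smallmatrix}\right)$.

\begin{theorem}\label{thm:cartan}
Let $\cG$ be a limit of algebraic graphs $\cG_i$ with $\theta(\cG_i)\le\theta<2$. Then $ab\le\theta^2$, so that $C(\cG)$ is of type $A_1\times A_1$, $A_2$, $B_2$ or $G_2$. Moreover $n/s\le h-1$, where $h=2,3,4,6$ is the corresponding Coxeter number.
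\end{theorem}

The main step is Proposition \ref{prop:conv}: up to modules of rank zero, convolution of kernels multiplies ranks and preserves purity. It follows that the limit distribution of the squared normalized eigenvalues has integer moments and is supported in $[0,ab]$. Fekete's theorem on integer polynomials then gives $ab\le\theta^2$, and a count of non-backtracking walks bounds $n/s$.

Several of these ingredients have earlier counterparts. Mu\~noz, Occhetta, Sol\'a Conde and Watanabe \cite{MOSW} attach a Cartan matrix of intersection numbers to the smooth $\P^1$-fibrations of certain Fano manifolds, and bound the dimension by showing that it is of finite type. The finiteness of the ranks of a holonomic bimodule is in \cite{LT}. Convolution modulo negligible objects is well established on commutative algebraic groups \cite{GL,FFK}, and it has been used to compute limit spectra of Cayley sum graphs \cite{FFKW1,FFKW2}; in our situation there is no group. Lemma \ref{lem:pairing} is a Hodge-theoretic form of Katz's orthogonality relations \cite{Ka}, and Section \ref{sec:walks} follows the positivity method of \cite{Se1,CKN}. For obstructions to algebraic constructions in a different extremal problem, see \cite{BBK}.

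Problem \ref{prob:moore} for arbitrary graphs remains open. Our argument also needs $I$ to be irreducible and the characteristic to be large, and it uses the eigenvalue bound over all large extensions of the ground field.

\section{Preliminaries}\label{sec:prelim}

A variety is a separated scheme of finite type over a field; nilpotents will play no role. In a Laurent series in $t^{-1}$, dots stand for terms of lower degree in $t$.

\subsection{Weight polynomials}\label{ssec:weights}

The {\it weight polynomial} of a complex variety $Z$ is
$$
w(Z)=\sum_{i,m}(-1)^i\dim\operatorname{gr}^W_mH^i_c(Z,\Q)\,t^m .
$$
Now let $k$ be a field with $q_0$ elements, and write $q=q_0^r$. A {\it counting function} is an element of the ring of functions of $r$ generated by $q^{-1}$ and the numbers $\#Z(\F_q)$, for varieties $Z$ over $k$. By the trace formula and \cite{De}, a counting function has a unique finite expansion $f(r)=\sum n_\alpha\alpha^r$, with $n_\alpha\in\Z$ and with algebraic numbers $\alpha$ of absolute value $q_0^{m(\alpha)/2}$, $m(\alpha)\in\Z$. The rule $w(f)=\sum n_\alpha t^{m(\alpha)}$ defines a ring homomorphism. In particular it defines $w(Z)$ for $Z$ over $k$.

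The two notions agree in families. Let $S$ be an integral scheme of finite type over $\Z$ whose function field is embedded in $\C$, and let $Z\to S$ be separated of finite type. Then $w(Z_\C)=w(Z_z)$ for every point $z$, with values in a finite field, of some dense open subset of $S$. Indeed, additivity and resolution of singularities reduce this to smooth projective families, where both sides are the signed Poincar\'e polynomial.

A sequence $r\to\infty$ is {\it recurrent} if $(\alpha/|\alpha|)^r\to1$ along it for every algebraic number $\alpha\ne0$. Such sequences exist, by Dirichlet's theorem and a diagonal argument.

\begin{lemma}\label{lem:count}
If a counting function satisfies $f(r)=O(q^{m/2})$, then $w(f)=\gamma t^m+\cdots$, where $\gamma$ is the limit of $f(r)/q^{m/2}$ along any recurrent sequence.
\end{lemma}

\begin{proof}
The function $\sum_{r\ge1}f(r)x^r=\sum n_\alpha\alpha x/(1-\alpha x)$ has no pole in $|x|<q_0^{-m/2}$. Hence $n_\alpha=0$ when $m(\alpha)>m$, and the limit equals $\sum_{m(\alpha)=m}n_\alpha$.
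\end{proof}

\subsection{Mixed Hodge modules}\label{ssec:mhm}

A mixed Hodge module $M$ on a complex variety has an underlying rational perverse sheaf $\rat M$. On a smooth variety it also has an underlying regular holonomic $D$-module, which corresponds to $\rat M\otimes\C$. We use the following facts from \cite{Sa1,Sa2}.
\begin{itemize}
\item[(H1)] The six operations and the duality $\D$ are compatible with those on the underlying objects. Upper bounds on weights are preserved by $f_!$ and $f^*$ and add under $\otimes$; lower bounds are preserved by $f_*$ and $f^!$. External products and intermediate extensions of pure modules are pure. If $f$ is proper and $M$ is pure of weight $m$, then $H^if_*M$ is pure of weight $m+i$.
\item[(H2)] Simple modules are pure. If $M$ is pure of weight $m$, then $\rat M$ is semisimple and $\D M\cong M(m)$.
\item[(H3)] If $M$ and $M'$ are pure of weights $m$ and $m'$, then $V=\Hom(\rat M,\rat M')$ is a pure Hodge structure of weight $m'-m$, and the evaluation $V\otimes M\to M'$ is a morphism of Hodge modules. This is the theorem of the fixed part.
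\end{itemize}

Let $K(X)$ be the Grothendieck group of mixed Hodge modules on $X$, and let $\LL$ be the class of $\Q(-1)$. For $f:Z\to X$ we put $[Z]=[f_!\Q_Z]\in K(X)$. The weight polynomial of compactly supported cohomology gives a map $\chi:K(X)\to\Z[t^{\pm1}]$, and by base change
\begin{equation}\label{eq:fiber}
\chi([Z]\otimes[Z'])=w(Z\times_XZ').
\end{equation}

Let $H$ be the $\Q$-vector space with basis the simple rational perverse sheaves on $X$. It carries the positive definite form $\langle\cA,\cA'\rangle=\dim\Hom(\cA,\cA')$, for which this basis is orthogonal. Let $H_0\subset H$ be the span of the classes $[\rat M]$ with $M$ pure, and put $\widehat H=H_0\otimes\Q((t^{-1}))$. We define an additive map $\cl:K(X)\to\widehat H$ by $\cl M=[\rat M]\,t^m$ for $M$ pure of weight $m$.

\begin{lemma}\label{lem:pairing}
There is a symmetric $\Q((t^{-1}))$-bilinear form on $\widehat H$ with $(\cl x,\cl y)=\chi(x\otimes y)$ for all $x,y\in K(X)$. If $z=\sigma t^m+\cdots$ with $\sigma\in H_0$, then
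$$(z,z)=\langle\sigma,\sigma\rangle t^{2m}+\cdots.$$
\end{lemma}

\begin{proof}
For $M$ and $N$ pure of weights $m$ and $m'$, put $\beta(M,N)=t^{-m-m'}\chi(M\otimes N)$. We first check that $\beta$ descends to $H_0$. By semisimplicity, a linear relation among the classes $[\rat M]$ amounts to an isomorphism $\bigoplus\rat M_i\cong\bigoplus\rat M_j'$, with all $M_i$ and $M_j'$ pure. Shift the weight filtration on each $H^*_c(M_i\otimes N)$ by the weight of $M_i$, and do the same for the $M_j'$. By (H3), every component of the isomorphism and of its inverse respects the shifted filtrations. Hence $\sum\beta(M_i,N)=\sum\beta(M_j',N)$, and we obtain the required form by extending scalars.

The group $H^i_c(M\otimes N)$ is dual to $\Hom(\rat M,\rat\D N[-i])$, so it vanishes for $i>0$. For $i<0$ its weights are less than $m+m'$, by (H1). For $i=0$ it is pure of weight $m+m'$ and of dimension $\langle\rat M,\rat N\rangle$, by (H2) and (H3). Thus $\beta(M,N)=\langle\rat M,\rat N\rangle+\cdots$, which gives the last assertion.
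\end{proof}

\subsection{Holonomic bimodules}\label{ssec:bimod}

For $D$-modules we refer to \cite{HTT}. Fix $n\ge1$. A {\it chart} is an irreducible affine complex variety $X$ with an \'etale map to $\A^n$. Its ring of differential operators $D_X$ is a simple Noetherian domain, so it has a skew field of fractions $Q_X$, which is flat over $D_X$. The canonical bundle of a chart is trivialized. Hence, for charts $X$ and $Y$, a $D$-module $M$ on $X\times Y$ is the same as a $(D_X,D_Y)$-bimodule. We put
$$
V(M)=Q_X\otimes_{D_X}M,\qquad\rk M=\dim_{Q_X}V(M).
$$
The functor $V$ is exact. We call $M$ {\it negligible} if $V(M)=0$, that is, if $M$ is a torsion $D_X$-module.

\begin{lemma}\label{lem:rank}
Let $M$ be a holonomic $D$-module on a product of charts $X\times Y$.
\begin{enumerate}
\item The rank of $M$ is finite.
\item Every nonzero element of $D_Y$ acts bijectively on $V(M)$. Hence $V(M)$ is a $(Q_X,Q_Y)$-bimodule.
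\item External products of holonomic modules are negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we argue as in \cite[Proposition 2.3]{LT}. The direct image of $M$ on $\A^{2n}$ is $M$ with scalars restricted to the Weyl algebra, and it is holonomic. Its Hilbert function for a good Bernstein filtration is therefore at most $(e+o(1))j^{2n}/(2n)!$, for some $e$. Suppose that $\rho$ elements of $M$ are independent over $D_X$. They generate a free module over the $n$-th Weyl algebra, which contributes at least $(\rho+o(1))j^{2n}/(2n)!$ to this function. So $\rho\le e$.

For (2) we may assume, by exactness, that $M$ is simple and $V(M)\ne0$. The $D_Y$-torsion elements form a sub-bimodule, which is $0$ or $M$. Suppose it is $M$, and choose finitely many elements of $M$ spanning $V(M)$. By the Ore condition one nonzero element of $D_Y$ kills them all, and then it kills $V(M)$. This is impossible, because $D_Y$ is simple. Thus nonzero elements of $D_Y$ act injectively on $M$, hence on $V(M)$, and we conclude by (1).

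Finally, (3) holds because a holonomic $D_X$-module contains no copy of $D_X$.
\end{proof}

Through the associated $D$-modules, the rank is defined for mixed Hodge modules and for perverse sheaves on $X\times Y$, and it gives a linear form on $H$. By (H2) and additivity, $\rk\D M=\rk M$ for every mixed Hodge module $M$.

\section{Algebraic graphs}\label{sec:graphs}

\begin{definition}\label{def:graph}
An {\it algebraic graph} over a field is a triple $\cG=(P,L,I)$ of geometrically irreducible quasi-projective varieties such that $\dim P=\dim L=n$, $I$ is locally closed in $P\times L$, and the generic fibers of $I\to P$ and $I\to L$ are geometrically irreducible of dimension $s\ge1$. It has {\it complexity at most $c$} if $P,L\subset\P^c$ and each of $P$, $L$, $I$ is the difference of two closed sets defined by at most $c$ equations of degree at most $c$.
\end{definition}

Over a finite field, $\cG(\F_q)$ has vertex set $P(\F_q)\sqcup L(\F_q)$ and edge set $I(\F_q)$. By the Lang--Weil estimates \cite{LW}, it has $(1+o(1))q^n$ vertices on each side and $(1+o(1))q^{n+s}$ edges. We call $\cG$ {\it almost regular} if the maximal degree is at most $(1+o(1))q^s$.

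\begin{notation}
We denote by $\Omega_j$ the variety of walks of length $2j$ which start in $P$. It is an iterated fiber product of $2j$ copies of $I$, with $\Omega_0=P$, and the endpoints give a map $\Omega_j\to P\times P$. The closed walks form a subvariety $\Omega_j^\circ$.
\end{notation}

\subsection{Limits in characteristic zero}\label{ssec:limits}

\begin{definition}\label{def:limit}
Let $\cG_i$ be a sequence of almost regular algebraic graphs over finite fields, all with the same $n$ and $s$. A complex algebraic graph $\cG=(P,L,I)$ with these invariants is a {\it limit} of the $\cG_i$ if $P$ and $L$ are charts and, for each $j$, the polynomials $w(\Omega_j)$ and $w(\Omega_j^\circ)$ of $\cG$ agree with those of $\cG_i$ for all large $i$.
\end{definition}

We may {\it shrink} an algebraic graph by replacing $P$ and $L$ with dense open subsets and restricting $I$. This replaces $\cG(\F_q)$ with an induced subgraph, so by interlacing it does not increase $\theta(\cG)$.

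\begin{lemma}\label{lem:limit}
Let $\cG_i$ be algebraic graphs of bounded complexity over finite fields whose characteristics tend to infinity. After passing to a subsequence and shrinking, they have a limit.
\end{lemma}

\begin{proof}
We may assume that $n$, $s$ and the numbers and degrees of the equations are constant. The coefficients then give points $z_i$ of an affine space over $\Z$. Let $S$ be minimal among the closed subsets which contain $z_i$ for infinitely many $i$, and keep only those $i$. Then $S$ is irreducible, each of its dense open subsets contains almost all $z_i$, and its function field has characteristic zero.

The conditions of Definition \ref{def:graph} are constructible, so the universal triple $(P,L,I)$ is an algebraic graph at the generic point of $S$. There we choose dense affine open subsets of the reduced varieties $P$ and $L$ which are \'etale over $\A^n$, and over which all fibers of $I$ are geometrically irreducible of dimension $s$. These subsets spread out over a dense open subset of $S$, and we shrink all the graphs accordingly. The Lang--Weil estimates, applied to the fibers, show that the resulting $\cG_i$ are almost regular. It remains to embed the function field of $S$ in $\C$ and to apply Section \ref{ssec:weights} to $\Omega_j$ and $\Omega_j^\circ$.
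\end{proof}

\subsection{Convolution of kernels}\label{ssec:conv}

Let $X$, $Y$, $Z$ be charts of dimension $n$. Let
$$\iota:X\times Y\times Z\to X\times Y\times Y\times Z,\qquad\pi:X\times Y\times Z\to X\times Z$$
be the diagonal embedding and the projection. The {\it convolution} of $x\in K(X\times Y)$ and $y\in K(Y\times Z)$ is $x*y=\pi_!\iota^*(x\boxtimes y)$. On classes of varieties it is the fiber product over $Y$.

\begin{proposition}\label{prop:conv}
Let $M$ and $N$ be pure Hodge modules of weights $m$ and $m'$ on $X\times Y$ and $Y\times Z$. There is a pure Hodge module $E$ of weight $m+m'-n$ and rank $\rk M\cdot\rk N$ such that $[M]*[N]\equiv(-1)^n[E]$ modulo classes of negligible modules.
\end{proposition}

\begin{proof}
Put $M\circledast N=\pi_*\iota^!(M\boxtimes N)[n]$. The class of $\D(\D M\circledast\D N)$ is $(-1)^n[M]*[N]$, and duality preserves ranks. It is therefore enough to show that $[M\circledast N]$ is congruent to the class of a pure module of weight $m+m'+n$ and rank $\rk M\cdot\rk N$.

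{\it Step 1: ranks.} The complex of $D$-modules underlying $M\circledast N$ is $M\otimes^{L}_{D_Y}N$. By Lemma \ref{lem:rank}(2) and flatness,
$$
Q_X\otimes_{D_X}\bigl(M\otimes^L_{D_Y}N\bigr)\cong V(M)\otimes^L_{D_Y}N\cong V(M)\otimes_{Q_Y}V(N).
$$
Hence $H^i(M\circledast N)$ is negligible for $i\neq0$, and has rank $\rk M\cdot\rk N$ for $i=0$. This step applies to mixed modules as well.

{\it Step 2: a pure model.} Take a Whitney stratification of $X\times Y$ adapted to $M$. By generic smoothness there is a dense principal open subset $Y^\circ\subset Y$ over which every stratum is submersive or empty. Over $Y^\circ$ the characteristic variety of $M$ contains no covector $(0,\eta)$ with $\eta\ne0$, so $\iota$ is non-characteristic for $M\boxtimes N$. On this module we then have $\iota^!\cong\iota^*(-n)[-2n]$. By (H1),
$$G^\circ:=\iota^!(M\boxtimes N)[n]\big|_{X\times Y^\circ\times Z}$$
is a pure Hodge module of weight $m+m'+n$. Its $D$-module is the restriction of $M\otimes_{\cO_Y}N$.

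Let $\overline Y$ be a smooth projective compactification of $Y$. Since $Y^\circ$ is affine, its complement in $\overline Y$ is a divisor. Let $j$ be the inclusion of $X\times Y^\circ\times Z$ in $X\times\overline Y\times Z$, and let $\bar\pi$ be the projection of the latter to $X\times Z$. Put
$$G=j_*G^\circ,\qquad G_0=j_{!*}G^\circ\subset G.$$
Then $\bar\pi_*G=M'\circledast N$, where $M'$ is the localization of $M$ to $X\times Y^\circ$. The kernel and cokernel of $M\to M'$ are $D_Y$-torsion, hence negligible by Lemma \ref{lem:rank}(2). By Step 1, the cone of $M\circledast N\to\bar\pi_*G$ has negligible cohomology.

{\it Step 3: the boundary.} Let $U\subset\overline Y$ be an affine open set on which the boundary is defined by a function $g$, and let $U^\circ=U\cap Y^\circ$, which is a chart. We claim that the sections of $G/G_0$ over $X\times U\times Z$ are $D_X$-torsion. They are sums of classes $\xi$ of tensors $v\otimes v'$, where $v$ is a section of $M$ over $X\times U^\circ$ and $v'$ is a section of $N$ over $U^\circ\times Z$.

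By Lemma \ref{lem:rank}, applied on $X\times U^\circ$, the images of $v,gv,g^2v,\dots$ under $V$ are linearly dependent, and $g$ acts injectively on their span. Cancelling a power of $g$, clearing denominators and killing torsion, we find operators $R_i\in D_X$ with
$$
R_0v=\sum_{i\ge1}R_i\,g^iv,\qquad R_0\ne0.
$$
Since $g$ commutes with $D_X$, it follows that $R_0g^l\xi=\sum_{i\ge1}R_ig^{l+i}\xi$ for all $l\ge0$. Now $G/G_0$ is supported on the boundary, so $g^l\xi=0$ for large $l$. By descending induction every $g^l\xi$ is $D_X$-torsion, and the claim follows.

The complex $\bar\pi_*(G/G_0)$ is computed by a \v Cech--de Rham complex along $\overline Y$. Its differentials are $D_X$-linear and, by the claim, its terms are $D_X$-torsion. So its cohomology is negligible. Consequently $H^i(M\circledast N)$ and $H^i\bar\pi_*G_0$ have the same non-negligible composition factors, for every $i$. By Step 1 and (H1), the module $H^0\bar\pi_*G_0$ has the required class, rank and weight.
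\end{proof}

\subsection{The Cartan matrix of an algebraic graph}\label{ssec:cartan}

Let $\cG=(P,L,I)$ be a complex algebraic graph in which $P$ and $L$ are charts, and let $I^t\subset L\times P$ be the transpose of $I$. We write $IC(I)$ for the intersection cohomology Hodge module of the closure of $I$. It is pure of weight $n+s$.

\begin{definition}\label{def:cartan}
The {\it Cartan matrix} of $\cG$ is
$$
C(\cG)=\begin{pmatrix}2&-a\\-b&2\end{pmatrix},\qquad a=\rk IC(I),\quad b=\rk IC(I^t).
$$
\end{definition}

The proof of Lemma \ref{lem:rank}(2) shows that $a=0$ if and only if $b=0$, so this is a generalized Cartan matrix. It is of finite type exactly when $ab\le3$.

We will relate it to the normalized two-step kernel $\cT=\LL^{-s}[I]*[I^t]\in K(P\times P)$. The convolution powers of $\cT$ are $\cT^j=\LL^{-js}[\Omega_j]$. Let $\cA_\Delta=\Q_\Delta[n]$ be the simple perverse sheaf of the diagonal. Its bimodule is $D_P$, so it has rank one.

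\begin{corollary}\label{cor:powers}
For each $j\ge0$ there is a pure Hodge module $E_j$ of weight $n$ and rank $(ab)^j$ such that $\cT^j\equiv(-1)^n[E_j]$, modulo negligible modules and modules of weight less than $n$. Moreover $\rat E_0=\cA_\Delta$.
\end{corollary}

\begin{proof}
The case $j=0$ is clear. We have $[I]\equiv(-1)^{n+s}[IC(I)]$ modulo modules of weight less than $n+s$, and likewise for $I^t$. Multiplication by $\LL^{-s}$ lowers weights by $2s$. Proposition \ref{prop:conv}, applied to each pair of simple constituents, now gives the case $j=1$, and then the general case by induction.
\end{proof}

\section{Classification of the Cartan matrices of algebraic graphs with $\theta<2$}\label{sec:class}

In this section we compare the integer $ab$ with the eigenvalues of the finite graphs. We begin over a fixed finite field, by expressing the contribution of the nontrivial eigenvalues through counting functions.

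\begin{notation}\label{not:measure}
Let $\cG$ be an almost regular algebraic graph over a finite field, with $\theta(\cG)\le\theta<\infty$. Let $A$ be the biadjacency matrix of $\cG(\F_q)$, and let $\tau_1\ge\tau_2\ge\cdots\ge0$ be the eigenvalues of $T=q^{-s}AA^t$. Then $\tau_2\le\theta^2+o(1)$. We put
$$\mu_q=q^{-n}\sum_{l\ge2}\delta_{\tau_l},$$
and we choose a weak limit $\mu_\cG$ of the $\mu_q$ along a recurrent sequence. It is a probability measure on $[0,\theta^2]$.
\end{notation}

If $\mathbf 1$ is the all-ones vector, then
\begin{equation}\label{eq:walks}
\tr T^j=q^{-js}\#\Omega_j^\circ(\F_q),\qquad\mathbf 1\cdot T^j\mathbf 1=q^{-js}\#\Omega_j(\F_q).
\end{equation}

\begin{lemma}\label{lem:perron}
Let $F\in\Z[x]$, let $\ell\ge\deg F+n$ and put $u=T^\ell\mathbf 1$. Then $w(u\cdot u)\ne0$, and
$$
w\bigl(\tr F(T)^2\bigr)-\frac{w(u\cdot F(T)u)^2}{w(u\cdot u)^2}=\Bigl(\int F^2\,d\mu_\cG\Bigr)t^{2n}+\cdots.
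$$
\end{lemma}

\begin{proof}
The bound on the degrees gives $\tau_1\le(1+o(1))q^s$, and the Cauchy--Schwarz inequality gives $\mathbf 1\cdot T\mathbf 1\ge(1+o(1))q^{n+s}$. Hence $\tau_1\sim q^s$ and, by Jensen's inequality, $u\cdot u\sim q^{n+2\ell s}$. By Lemma \ref{lem:count}, $w(u\cdot u)=t^{2n+4\ell s}+\cdots$.

Write $\mathbf 1=\sum\gamma_lv_l$ in an orthonormal eigenbasis of $T$ in which $v_1$ has nonnegative entries. Then $\gamma_1\ge1$ and $\sum\gamma_l^2=O(q^n)$, so
$$
\frac{u\cdot F(T)u}{u\cdot u}=\frac{\sum\gamma_l^2\tau_l^{2\ell}F(\tau_l)}{\sum\gamma_l^2\tau_l^{2\ell}}=F(\tau_1)+O\bigl(q^n\tau_1^{\deg F-2\ell}\bigr).
$$
By the choice of $\ell$, the square of this quotient is $F(\tau_1)^2+o(1)$. Therefore
$$
(u\cdot u)^2\tr F(T)^2-(u\cdot F(T)u)^2=q^{3n+4\ell s}\Bigl(\int F^2\,d\mu_q+o(1)\Bigr).
$$
The left side is a counting function by \eqref{eq:walks}, and the integral is bounded. We apply Lemma \ref{lem:count} and divide by $w(u\cdot u)^2$.
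\end{proof}

For the rest of this section, $\cG$ is a limit of algebraic graphs $\cG_i$ with $\theta(\cG_i)\le\theta$. After passing to a subsequence, the measures $\mu_{\cG_i}$ converge weakly to a probability measure $\mu$ on $[0,\theta^2]$.

\begin{proposition}\label{prop:moments}
With this notation:
\begin{enumerate}
\item each moment $\int x^j\,d\mu$ is an integer between $0$ and $(ab)^j$;
\item if $F\in\Z[x]$ vanishes on the support of $\mu$, then $F(ab)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\ell\ge n$ and consider polynomials $F=\sum f_jx^j\in\Z[x]$ of degree at most $\ell-n$. Since $\ell$ is arbitrary, this is no restriction. Let $\upsilon=\LL^{-\ell s}[\Omega_\ell]\in K(P)$, where $\Omega_\ell\to P$ is the initial vertex, and put $y=\upsilon\boxtimes\upsilon$. By \eqref{eq:fiber}, \eqref{eq:walks} and Definition \ref{def:limit},
\begin{gather*}
\chi\bigl(F(\cT)\otimes F(\cT)\bigr)=w\bigl(\tr F(T)^2\bigr),\\
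\chi\bigl(F(\cT)\otimes y\bigr)=w(u\cdot F(T)u),\qquad\chi(y\otimes y)=w(u\cdot u)^2,
\end{gather*}
where the right sides are computed for $\cG_i$ with $i$ large. Define
$$
z_F=\cl F(\cT)-\frac{\chi(F(\cT)\otimes y)}{\chi(y\otimes y)}\,\cl y\ \in\widehat H .
$$
Then $(z_F,z_F)$ is the series in Lemma \ref{lem:perron}. Letting $i\to\infty$, we get
$$(z_F,z_F)=\Bigl(\int F^2d\mu\Bigr)t^{2n}+\cdots.$$
By Lemma \ref{lem:pairing} and positive definiteness, $z_F=\sigma_Ft^n+\cdots$, where $\sigma_F\in H_0$ satisfies $\langle\sigma_F,\sigma_F\rangle=\int F^2d\mu$. As $\sigma_F$ is additive in $F$, polarization gives
\begin{equation}\label{eq:isometry}
\langle\sigma_F,\sigma_{F'}\rangle=\int FF'\,d\mu
\end{equation}
for any two such polynomials $F$ and $F'$.

By Lemma \ref{lem:rank}(3), only simple perverse sheaves of rank zero occur in $\cl y$. By Corollary \ref{cor:powers}, a simple perverse sheaf of positive rank therefore has the same coefficient in $\sigma_F$ as in $(-1)^n\sum f_j[\rat E_j]$. In particular
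$$\rk\sigma_F=(-1)^nF(ab).$$
If $F$ vanishes on the support of $\mu$, then $\sigma_F=0$ by \eqref{eq:isometry}. This proves (2).

The vector $\sigma_1$ has norm one, and its coefficient at $\cA_\Delta$ is $(-1)^n$. Hence $\sigma_1=(-1)^n\cA_\Delta$. By \eqref{eq:isometry}, the moment $\int x^jd\mu=\langle\sigma_{x^j},\sigma_1\rangle$ is the multiplicity of $\cA_\Delta$ in $\rat E_j$. Since $\rk\cA_\Delta=1$ and $\rk E_j=(ab)^j$, this proves (1).
\end{proof}

\begin{corollary}\label{cor:finite}
The support of $\mu$ lies in $[0,ab]$. If $\theta<2$, then $ab\le\theta^2$.
\end{corollary}

\begin{proof}
The first assertion follows from the bound on the moments. For the second we use Fekete's theorem \cite{Fe}: on a compact interval of length less than $4$, some nonzero integer polynomial has supremum norm less than $1$. Let $F$ be such a polynomial for $[0,\theta^2]$. The integer $\int F^2d\mu$ is less than $1$, so $F$ vanishes on the support of $\mu$. Write $F=(x-ab)^mF_1$, with $F_1\in\Z[x]$ and $F_1(ab)\ne0$. If $ab>\theta^2$, then $F_1$ also vanishes on the support of $\mu$, which contradicts Proposition \ref{prop:moments}(2).
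\end{proof}

\section{Non-backtracking walks on algebraic graphs}\label{sec:walks}

It remains to bound $n/s$. The estimate \eqref{eq:LP} cannot be applied with $\sqrt{ab}$ in place of $\theta$, because our graphs need not be regular and $\mu$ does not see every eigenvalue. We use instead a version of the linear programming argument for the limit measure. Define polynomials by
$$
U_0=1,\qquad U_1=x-1,\qquad U_{j+1}=(x-2)U_j-U_{j-1}.
$$

\begin{lemma}\label{lem:positive}
In the situation of Notation \ref{not:measure}, $\int U_j\,d\mu_\cG\ge0$ whenever $js<n$.
\end{lemma}

\begin{proof}
Put $d=q^s$. Let $B$ be the adjacency matrix of $\cG(\F_q)$, and let $\Lambda$ be its diagonal matrix of degrees. The matrices $B_i$ counting non-backtracking walks of length $i$ satisfy
$$
B_0=1,\quad B_1=B,\quad B_2=B^2-\Lambda,\quad B_{i+1}=B_iB-B_{i-1}(\Lambda-1)\quad(i\ge2).
$$
If we replace both $\Lambda$ and $\Lambda-1$ by the scalar $d$, the recursion produces $d^jU_j(B^2/d)$ in place of $B_{2j}$. So the difference of these two matrices is a sum of a bounded number of products of the following kind. Each has $2i$ factors $B$ and $j-i$ diagonal factors of norm $O(d)$, for some $i<j$, and at least one diagonal factor is $d-\Lambda$ or $d+1-\Lambda$. Such a factor has Hilbert--Schmidt norm $o(dq^{n/2})$, since the maximal and the average degree are both $(1+o(1))d$.

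Write $B=B'+B''$, where $B'$ has rank two and norm $O(d)$, and $B''$ has norm $O(\sqrt d)$, and expand the products. A term containing $B'$ has trace $O(d^{2j})$, which is $o(q^nd^j)$ because $js<n$. Every other term has trace $o(dq^{n/2})\cdot O(d^{j-1}q^{n/2})=o(q^nd^j)$, by the Cauchy--Schwarz inequality. Hence
$$
0\le\frac{\tr B_{2j}}{q^nd^j}=q^{-n}\tr U_j(B^2/d)+o(1)=2\int U_j\,d\mu_q+o(1).
$$
In the last equality we used that $U_j(\tau_1)=O(d^j)=o(q^n)$, and that the two sides of the graph differ in size by $o(q^n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cartan}]
Let $\mu$ be as in Section \ref{sec:class}. By Corollary \ref{cor:finite} we have $ab\le\theta^2<4$, and $\mu$ is supported in $[0,ab]$. According as $ab=0,1,2,3$, that is $h=2,3,4,6$, let $\Phi$ be the polynomial
\begin{align*}
x&=U_0+U_1,\\
x(x-1)&=U_0+2U_1+U_2,\\
x^2(x-2)&=U_0+3U_1+3U_2+U_3,\\
x^2(x-1)^2(x-3)&=U_0+4U_1+7U_2+7U_3+4U_4+U_5.
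\end{align*}
In each case $\Phi$ has degree $h-1$ and is nonpositive on $[0,ab]$, so $\int\Phi\,d\mu\le0$. Suppose that $n>(h-1)s$. Lemma \ref{lem:positive}, applied to the $\cG_i$, gives $\int U_j\,d\mu\ge0$ for $j\le h-1$. Then $\int\Phi\,d\mu\ge\int U_0\,d\mu=1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If the statement fails for some $c$ and $\theta$, there are counterexamples $\cG_i$ whose characteristics tend to infinity. Shrinking preserves $n$ and $s$ and does not increase $\theta(\cG_i)$. By Lemma \ref{lem:limit} we may therefore assume that the $\cG_i$ have a limit. Theorem \ref{thm:cartan} gives $ab\le\theta^2$, and hence $n/s\le h-1\le e(\theta)$, contrary to the choice of the $\cG_i$.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} also applies to non-bipartite graphs given by a symmetric variety $I\subset P\times P$. Taking $L=P$ produces the bipartite double cover, whose second eigenvalue is the second largest absolute value of an eigenvalue of the original graph.
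\end{remark}

\section{Algebraic graphs attaining the bounds}\label{sec:examples}

We finish by checking that known constructions make Theorem \ref{thm:main} sharp.

\begin{proposition}\label{prop:sharp}
Over every finite field there are algebraic graphs of absolutely bounded complexity for which $(\theta(\cG),n/s)$ equals $(0,1)$, $(1,2)$, $(\sqrt2,3)$ and $(\sqrt3,5)$. Moreover, for every $m\ge2$ and every odd prime $p$ there is an algebraic graph over $\F_p$, of complexity bounded in terms of $m$, with $\theta(\cG)\le2$ and $n/s=3m-3$.
\end{proposition}

\begin{proof}
Let $I$ be the complete flag variety of the split group of type $A_1\times A_1$, $A_2$, $B_2$ or $G_2$, and let $P$ and $L$ be its two partial flag varieties. They are defined over $\Z$, with $s=1$ and $n=1,2,3,5$. The graphs $\cG(\F_q)$ are the complete bipartite graph and the incidence graphs of the classical generalized triangle, quadrangle and hexagon of order $(q,q)$. Their second eigenvalues are $0$, $\sqrt q$, $\sqrt{2q}$ and $\sqrt{3q}$; see \cite[Table 1]{CKN}.

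For the second assertion, regard $G=\SL_2(\F_p[x]/x^m)$ as an algebraic group of dimension $3m$. Let $G_0=\SL_2$ be the subgroup of constant matrices. Let $G_1$ be the subgroup of upper triangular matrices with constant diagonal and upper entry of degree at most one. Put
$$P=G/G_0,\qquad L=G/G_1,\qquad I=G/(G_0\cap G_1).$$
The fibers of the two projections are $\P^1$ and $\A^1$, so this is an algebraic graph with $n=3m-3$ and $s=1$. The three subgroups are connected, so by Lang's theorem $\cG(\F_q)$ is the corresponding coset graph of $G(\F_q)$.

The group $\SL_2(\F_q[x])$ acts on the $(q+1)$-regular tree with a ray as fundamental domain. The first two vertices of the ray have stabilizers $G_0(\F_q)$ and $G_1(\F_q)$ \cite[Chapter II]{Se2}. The principal congruence subgroup $\Gamma(x^m)$ meets both trivially. Hence $\cG(\F_q)$ is the subgraph of the quotient of the tree by $\Gamma(x^m)$ induced on the vertices lying over these two, and all its vertices have trivial stabilizer.

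By Drinfeld's theorem, this quotient is a Ramanujan diagram \cite{Mo,Na}. This means that, apart from the simple eigenvalues $\pm(q+1)$, the spectrum of its adjacency operator lies in $[-2\sqrt q,2\sqrt q]$. The adjacency matrix of $\cG(\F_q)$ is a compression of this operator, so $\lambda_2(\cG(\F_q))\le2\sqrt q$.
\end{proof}

\end{document}
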